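\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\cB{\mathcal{B}}
\newcommand{\ua}{\underline{a}}
\newcommand{\ub}{\underline{b}}

\title{Large boundary of the Lagrange and Markov spectra near Hall's ray}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ and $M$ be the Lagrange and Markov spectra, and let $(\nu_F,c_F)$ be Freiman's gap, which precedes Hall's ray. Erazo, Matheus and Moreira showed that $\partial L\cap\partial M$ has Hausdorff dimension at least $0.04567\dots$ in every left neighborhood of $\nu_F$. We raise this bound to $D(\nu_F)>0.7$, the dimension of the set of real numbers whose best constant of Diophantine approximation is at most $\nu_F$.

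We also prove that $M\setminus L$ has dimension exactly $D(\nu_F)$ in every small left neighborhood of $\nu_F$. In particular, $\sup(M\setminus L)=\nu_F$, and the first decimal digit of $\dim_H(M\setminus L)$ is $7$.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Hall \cite{Ha47}, the Lagrange and Markov spectra have been studied through sums of Cantor sets of continued fractions. The link is Perron's description of the spectra. For a sequence $\ua=(a_n)_{n\in\Z}$ of positive integers, put
\[
\lambda_n(\ua)=[a_n;a_{n+1},\dots]+[0;a_{n-1},a_{n-2},\dots],
\]
and let $m(\ua)=\sup_n\lambda_n(\ua)$ and $\ell(\ua)=\limsup_{n\to\infty}\lambda_n(\ua)$. The finite values of $\ell$ form the Lagrange spectrum $L$, and those of $m$ form the Markov spectrum $M$. Both sets are closed and $L\subset M$. Every element of $M$ can be written as $m(\ua)=\lambda_0(\ua)$, and $L$ is the closure of the Markov values of periodic sequences \cite[Chapters 1 and 3]{CF}.

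Freiman \cite{Fr75} proved that $[c_F,\infty)\subset L$ for $c_F=4.527829566\dots$, and that $M$ misses $(\nu_F,c_F)$, where
\[
\nu_F=m\big(\overline{323444}\,313134^*313121133\,\overline{313121}\big)=4.527829538\ldots\in L.
\]
Here a bar denotes repetition and the asterisk marks position $0$.

Below Hall's ray $[c_F,\infty)$, the size of the spectra is governed by
\[
D(t)=\dim_H\Big\{x\in\mathbb R\setminus\mathbb Q:\ \limsup_{q\to\infty}\frac1{q\|qx\|}\le t\Big\},
\]
where $\|\cdot\|$ is the distance to the nearest integer. Moreira \cite{Mo18} showed that $D$ is continuous and that $L\cap(-\infty,t)$ and $M\cap(-\infty,t)$ both have dimension $\min\{1,2D(t)\}$.

\subsection{Boundary points near $\nu_F$}

Jeffreys, Matheus and Moreira \cite{JMM} found a sequence of gaps of $M$ converging to $\nu_F$, using a thickness argument that goes back to \cite{Mo96}. Erazo, Matheus and Moreira \cite[Theorem 1.1]{EMM} iterated that argument and proved that $\partial L\cap\partial M\cap[\nu_F-\varepsilon,\nu_F]$ has dimension at least $0.04567\dots$ for all $\varepsilon>0$. Our main result is the following.

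\begin{theorem}\label{thm:boundary}
For every $\varepsilon>0$,
\[
\dim_H\big(\partial L\cap\partial M\cap[\nu_F-\varepsilon,\nu_F]\big)\ \ge\ D(\nu_F)\ >\ 0.7 .
\]
The same bound holds for the set of points of $L\cap[\nu_F-\varepsilon,\nu_F]$ at which gaps of $M$ accumulate from both sides.
\end{theorem}

Near $\nu_F$, the spectrum $M$ lies in a sum of two Cantor sets of dimension $D(\nu_F)$. Thus the boundary has at least the full dimension of one summand.

\begin{remark}
We expect the dimension in Theorem \ref{thm:boundary} to tend to $D(\nu_F)$ as $\varepsilon\to0$, but we do not prove any upper bound. The local dimension of $L$ at $\nu_F$ is $1$ by \cite[Theorem 1.1]{EJM}. Hence any upper bound below $1$ would show that $L$ contains an interval below $c_F$, which is an open problem.
\end{remark}

\subsection{New portions of $M\setminus L$}

The first element of $M\setminus L$ was found by Freiman \cite{Fr68}. It is now known that $\inf(M\setminus L)=3$ \cite{ELMMV}, while the largest known elements are close to $3.942$ \cite{EJM}. The existence of elements near $\nu_F$ is asked in \cite{EJM}, and the determination of $\sup(M\setminus L)$ is posed as a problem in \cite{EMM}. The known dimension bounds are $0.594561<\dim_H(M\setminus L)<0.796445$, from \cite{EJM} and \cite{MMPV} respectively. Our construction gives a sharp result for this part of $\partial M$.

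\begin{theorem}\label{thm:difference}
For every sufficiently small $\varepsilon>0$,
\[
\dim_H\big((M\setminus L)\cap[\nu_F-\varepsilon,\nu_F]\big)=D(\nu_F).
\]
In particular, $\sup(M\setminus L)=\nu_F$ and $0.7<\dim_H(M\setminus L)<0.796445$.
\end{theorem}

The new part is the lower bound. The matching upper bound follows from \cite{EJM}.

\subsection{Organization of the paper}

In \cite{EMM}, one of the two continued fractions is kept at an endpoint of its Cantor set, and the other one has few choices. Here one of them follows a long periodic word of odd length, whose critical positions prevent it from branching at most scales. The other one is then almost unconstrained.

Section \ref{sec:general} contains general criteria for excluding branches, and all the numerical estimates. Section \ref{sec:orbit} constructs the periodic word and proves local uniqueness and self-replication for it. This scheme is due to Freiman and was developed in \cite{MM20}. Words made of three blocks of different lengths were used near $3$ in \cite{LMMV}, and the matching of scales through two independent multipliers comes from \cite{JMM,EMM}. Theorems \ref{thm:boundary} and \ref{thm:difference} are proved in Sections \ref{sec:boundary} and \ref{sec:difference}.

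\section{General criteria for excluding branches}\label{sec:general}

\subsection{Tracks and branches}

For a finite word $u$, let $u^T$ be its transpose, $q(u)$ the denominator of $[0;u]$, and $I(u)$ the interval of continued fractions beginning with $u$. Recall that
\[
q(u^T)=q(u),\qquad q(u)q(v)\le q(uv)\le 2q(u)q(v),\qquad \tfrac12\le q(u)^2|I(u)|\le 1 .
\]

We call $\ua$ \emph{admissible} if $m(\ua)\le\nu_F$. Its letters are then at most $4$. The right and left \emph{tracks} of $\ua$ are $a^+=(a_1,a_2,\dots)$ and $a^-=(a_{-1},a_{-2},\dots)$. For a track $x=(x_1,x_2,\dots)$, put
\[
\alpha_k=[x_k;x_{k+1},\dots],\qquad \beta_k=[0;x_{k-1},\dots,x_1],\qquad \sigma_k=q(x_1\dots x_{k-1})^{-2}.
\]
We call $\sigma_k$ the \emph{scale} at position $k$. If $x'$ agrees with $x$ before position $k$, then
\begin{equation}\label{eq:displacement}
[0;x']-[0;x]=(-1)^k\sigma_k\left(\frac1{\alpha_k+\beta_k}-\frac1{\alpha_k'+\beta_k}\right).
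\end{equation}

A \emph{branch} of $x$ is a track $x'\ne x$ of an admissible sequence. It is \emph{located} at the first position $k$ with $x'_k\neq x_k$. Its \emph{sign} and \emph{size} are the sign and the absolute value of the \emph{displacement} $[0;x']-[0;x]$. A branch is positive when it raises a letter at an even position or lowers a letter at an odd position. By \eqref{eq:displacement}, its size lies in $[\sigma_k/100,\sigma_k]$.

\begin{lemma}\label{lem:effect}
Let $\ua,\ub\in\{1,2,3,4\}^\Z$ agree at positions $0,\dots,i$, where $i\ge1$ and $a_i=4$. Let $\xi=[0;b^+]-[0;a^+]$ and $\eta=[0;b^-]-[0;a^-]$, and let $\sigma_i$ refer to $a^+$. Then
\begin{equation}\label{eq:effect}
\lambda_i(\ub)-\lambda_i(\ua)=(-1)^i\left(\kappa\,\xi/\sigma_i+\kappa'\sigma_i\,\eta\right),\qquad 16\le\kappa\le36,\quad 0<\kappa'\le1.
\end{equation}
In particular, if $|\eta|\le2|\xi|$ and $(-1)^i\xi>0$, then
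\begin{equation}\label{eq:pin}
|\xi|\le\sigma_i\,\big(m(\ub)-\lambda_i(\ua)\big).
\end{equation}
The symmetric statements hold on the left track.
\end{lemma}

\begin{proof}
By \eqref{eq:displacement}, the change in $[a_i;a_{i+1},\dots]$ is $(-1)^i(\alpha_i+\beta_i)(\alpha_i'+\beta_i)\,\xi/\sigma_i$. The derivative of $y\mapsto[0;a_{i-1},\dots,a_1,a_0+y]$ has sign $(-1)^i$ and modulus at most $\sigma_i$. This gives \eqref{eq:effect}, and \eqref{eq:pin} follows.
\end{proof}

\subsection{Forbidden words and stretches}

We start from the following result of \cite[Section 4]{JMM}, which is restated in \cite[Lemma 3.1]{EMM}.

\begin{lemma}\label{lem:JMM}
If $4.5278295<m(\ua)=\lambda_0(\ua)\le\nu_F$, then, up to transposition,
\[
\ua=\dots44313134^*313121133\dots
\]
\end{lemma}

\begin{lemma}\label{lem:forbidden}
An admissible sequence contains none of the words
\[
14,\ 24,\ 433,\ 434,\ 2343,\ 11343,\ 444321,\ 444322,\ 32344321,\ 31313c\ \ (c\le3),
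\]
nor their transposes.
\end{lemma}

\begin{proof}
A $4$ next to a $1$ or a $2$ has $\lambda>4+\frac13+\frac15>\nu_F$. Once $14$, $24$ and their transposes are excluded, every tail $[0;c,\dots]$ exceeds $0.23$, and for $c\le3$ it lies between
\[
\theta_-=[0;\overline{3,1}]=0.2637626\dots\quad\text{and}\quad\theta_+=[0;\overline{1,3}]=0.7912878\dots
\]
The value of $\lambda$ at the marked letter is therefore bounded below as follows:
\[
\begin{array}{ll@{\qquad}ll}
4^*33,\ 4^*34 & 4+0.23+0.3, & 444^*321,\ 444^*322 & 4+0.2360+0.2920,\\
234^*3 & 4+\frac27+\theta_-, & 32344^*321 & 4+0.2330+0.2949,\\
1134^*3 & 4+\frac3{11}+\theta_-, & 313^*13c & 3+0.7635+0.7654 .
\end{array}
\]
All these numbers exceed $\nu_F$.
\end{proof}

Throughout the paper,
\[
P=313121,\qquad Q=444323 .
\]
A \emph{$P$-stretch} in a track is an occurrence of a prefix of $\overline P$ preceded by $2$ or by $33$. A \emph{$Q$-stretch} is an occurrence of a prefix of $\overline Q$. The \emph{type} of a stretch beginning at position $k$ is $(-1)^k$.

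\begin{lemma}\label{lem:stretch}
A branch located in a stretch has sign opposite to the type of the stretch. The only possible exception is at the second letter of a $Q$-stretch that is preceded neither by $23$ nor by $113$.
\end{lemma}

\begin{proof}
A branch whose sign equals the type raises the first, third or fifth letter of a period, or lowers the second, fourth or sixth. In a $P$-stretch, this creates $14$, $24$, $334$ or $c31313$ with $c\le3$. In a $Q$-stretch, apart from the stated exception, it creates $41$, $42$, $2343$, $11343$, $433$, $434$, $444321$ or $444322$.
\end{proof}

\subsection{Five local configurations}

\begin{lemma}\label{lem:local}
Suppose that a track contains one of the following words, with the underlined letter at an even position $k$. Sizes are given as multiples of $\sigma_k$. For odd $k$, exchange ``positive'' and ``negative''.
\begin{itemize}
\item[(Q)] $Q\,44\underline4323\,444$. No negative branch has size in
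\[
(0.003,\,0.0274)\cup(0.0427,\,0.051)\cup(0.05342,\,7.9).
\]
\item[(S)] $Q\,44\underline44\,3234443$. Negative branches located at or before $k$ have size in
\[
[0.0245,\,0.0506]\cup[7.9,\infty).
\]
Positive branches located after $k$ have size in
\[
(0,\,2.1\cdot10^{-6}]\cup[2.7\cdot10^{-5},\,0.003].
\]
\item[(E)] $P\,3131\underline13\,Q$. Positive branches located at $k$ or $k+1$ have size in $[0.0109,\,0.1971]$. Also $|\sigma_k/\sigma_{k+4}-13344|<1$.
\item[(F)] $Q\,444\,31313\underline4313121133$. Positive branches located in $[k-4,k-1]$ have size in
\[
[0.44,\,1.135]\cup[1.99,\,2.215]\cup[2.337,\,141.5].
\]
Also $|\sigma_{k-6}/\sigma_k-104982|<1$.
\item[(R)] $P^T\,331121313\underline431313\,444$. No negative branch has size in $(0.434,\,142)$.
\end{itemize}
\end{lemma}

\begin{proof}
We apply \eqref{eq:displacement} at the positions $j$ in the table below. The displayed words determine $\alpha_j$ and $\beta_j$ to within $2\cdot10^{-6}$. Note that a branch located before $j$ is larger than every branch of the same sign located at or after $j$.
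\begin{center}\footnotesize
\begin{tabular}{cccccll}
 & $j-k$ & $\alpha_j$ & $\beta_j$ & $\sigma_j/\sigma_k$ & $\alpha_j'$ & size\\ \hline
(Q) & $0$ & $4.291283$ & $0.236237$ & $1$ & $[4.2307,\alpha_j)$ & $\le0.003$\\
 & & & & & $[3.558257,3.791288]$ & $[0.02741,0.04268]$\\
 & & & & & $[3.409543,3.441743]$ & $[0.05101,0.05342]$\\
 & $-2$ & $4.236237$ & $0.291283$ & $329.97$ & $\le3.791288$ & $\ge7.93$\\ \hline
(S) & $0$ & $4.233031$ & $0.236237$ & $1$ & $[3.409543,3.791288]$ & $[0.02453,0.05055]$\\
 & & & & & $(\alpha_j,4.2914]$ & $\le0.0029$\\
 & $-2$ & $4.236059$ & $0.291283$ & $329.97$ & $\le3.791288$ & $\ge7.93$\\
 & $3$ & $2.309018$ & $0.309017$ & $1/3372.3$ & $[2.263762,\alpha_j)$ & $\le2.1\cdot10^{-6}$\\
 & & & & & $\le1.791288$ & $\ge2.7\cdot10^{-5}$\\ \hline
(E) & $0$ & $1.309018$ & $0.791182$ & $1$ & $[1.358257,2.791288]$ & $[0.0109,0.1971]$\\ \hline
(F) & $-1$ & $3.234522$ & $0.790089$ & $14.3648$ & $[2.263762,2.791288]$ & $[0.4417,1.1347]$\\
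 & & & & & $[1.693605,1.791288]$ & $[1.9955,2.2145]$\\
 & & & & & $\le1.641743$ & $\ge2.3377$\\
 & $-5$ & $3.790086$ & $0.236059$ & $5849.97$ & $[3.4329,\alpha_j)$ & $\le141.5$\\ \hline
(R) & $0$ & $4.263846$ & $0.263984$ & $1$ & $[1.263762,\alpha_j)$ & $\le0.4338$\\
 & $-5$ & $2.790086$ & $0.565679$ & $4063.8$ & $\ge3.23604$ & $\ge142.04$\\ \hline
\end{tabular}
\end{center}
The ranges for $\alpha_j'$ follow from Lemma \ref{lem:forbidden} and the bounds on tails in its proof. We list the beginnings that they cover.

In (Q) and (S), a branch located at $k$ continues with $31$, $322$ or $323$, because $32344321$ is forbidden. There is no negative branch at $k-1$, since the letter there is $4$. In (S), a branch located after $k$ has $\alpha_k'\le4.2914$, because $444321$ and $444322$ are forbidden.

In (E), $\alpha_k'$ begins with $11$, $12$ or $2$.

In (F), the three ranges for $\alpha'_{k-1}$ correspond to the beginning $2$, to $112$ or $113$, and to $111$, $12$ or $13$. The bound on $\alpha'_{k-5}$ again uses $444321$ and $444322$.

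In (R), no negative branch is located in $[k-4,k-1]$, since $14$ is forbidden. At $k-5$, the smallest continuation begins with $344$, since $11343$ is forbidden.

Finally, the two scale ratios are $(72+55\beta_k)^2$ in (E), and $(307+72\beta_{k-6})^2$ with $\beta_{k-6}=0.236237\dots$ in (F).
\end{proof}

\subsection{Free words}

For a finite set $\cB$ of words, none of which is a prefix of another, let $\cB^*$ be the set of finite concatenations of its elements. Let $K(\cB)$ be the Gauss--Cantor set of the numbers $[0;\gamma_1\gamma_2\cdots]$ with $\gamma_i\in\cB$.

We will use the following bound several times. In a sequence without $14$ and $41$, a letter at most $3$ that is not the middle of $31313$ has
\begin{equation}\label{eq:three}
\lambda\le3+\theta_++0.7363<4.5276 .
\end{equation}

\begin{lemma}\label{lem:D}
$D(\nu_F)>0.7$.
\end{lemma}

\begin{proof}
The dimension $d$ of $K(\{1,2,3\})$ satisfies $0.705<d<0.706$ \cite{He,Je}. Let $\rho$ be the $d$-conformal probability measure on this set. Thus
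\[
\rho(I(uv))=\int_{I(v)}\big(q(u)+q(u')x\big)^{-2d}\,d\rho(x),
\]
where $u'$ is $u$ without its last letter. For $v=31313$ and any $u$, this gives
\[
\frac{\rho(I(uv))}{\rho(I(u))}\le(72+19\theta_-)^{-1.41}\left(\frac{1+\theta_+}{1+\theta_-}\right)^{1.412}<0.0036 .
\]
Let $W_n$ be the set of words in $\{1,2,3\}^n$ that avoid $v$, and let $p_n=\sum_{u\in W_n}\rho(I(u))$. Then $p_{n+1}\ge p_n-0.0036\,p_{n-4}$, so $p_{n+1}\ge0.996\,p_n$ by induction.

Let $\varphi$ be the golden ratio. Since $\rho(I(u))\le q(u)^{-2d}$ and $q(u)\ge\varphi^{n-1}$,
\[
\sum_{u\in W_n}q(u)^{-1.4}\ge0.996^n\varphi^{0.01(n-1)}\longrightarrow\infty .
\]
Hence $K(\{u2:u\in W_n\})$ has dimension greater than $0.7$ for large $n$. Its elements avoid $31313$, so \eqref{eq:three} gives the result.
\end{proof}

The next proof uses the comparison of continuations from \cite{MM20,MMPV}.

\begin{lemma}\label{lem:free}
Let $0.7<s<D(\nu_F)$. There are a set $\cB$ with $\dim_HK(\cB)>s$, a number $t_0<\nu_F$, and words $g_-,g_+$, with $g_-$ beginning with $2$, that have the following property. In any sequence, $\lambda\le t_0$ at every position of a subword $g_-\gamma g_+$ with $\gamma\in\cB^*$.
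\end{lemma}

\begin{proof}
By \cite[Lemma 2]{Mo18}, there are $t'\in(4.5,\nu_F)$ and $\cB$ with $\dim_HK(\cB)>s$ such that every bi-infinite concatenation of words of $\cB$ has Markov value at most $t'$.

We claim that there are a word $g$ and letters $c_1<c_2<c_3$ such that each $gc_i$ is a prefix of an element of $\cB^*$. Indeed, $|I(u1)|\le|I(u)|/2$, and $|I(uc)|\le0.172\,|I(u)|$ for $c\ge2$. Since $0.5^{0.7}+0.172^{0.7}<1$, the failure of the claim would give $\sum_{\gamma\in\cB^*}q(\gamma)^{-1.4}<\infty$, contradicting $s>0.7$. This series is invariant under transposition, so there are also $g'$ and $c_1'<c_2'<c_3'$ such that each $c_i'g'$ is a suffix of an element of $\cB^*$.

Consider the sequence $\overline2\,c_2'g'\gamma gc_2\,\overline2$. Each of its two ends lies between two continuations allowed by $\cB$. By monotonicity, $\lambda\le t'$ inside $g'\gamma g$. Elsewhere $\lambda\le4.5$, because $c_2,c_2'\le3$. Now take $g_-=2^nc_2'g'$ and $g_+=gc_22^n$ with $n$ large.
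\end{proof}

A \emph{safe tail} is an infinite concatenation of words of the forms $2$, $2P^R2$ and $g_-\gamma g_+$, or a sequence $g_-\gamma_1\gamma_2\cdots$ with $\gamma_i\in\cB$. We may assume $t_0\ge4.5278295$. By \eqref{eq:three} and Lemma \ref{lem:free}, we then have $\lambda\le t_0$ along a safe tail, whatever precedes it.

\section{A periodic orbit near $\nu_F$}\label{sec:orbit}

Fix $\varepsilon>0$ and $s\in(0.7,D(\nu_F))$, and take $\cB,g_\pm,t_0$ as above.

\subsection{The word}

For positive integers $n_1,n_2,u$, put
\begin{gather*}
Z=313121133\,P^{n_1}\,313113\,Q\,4,\qquad A_u=Z\,Q^u\,444\,Z^T,\\
B=31313\,Q^{n_2}\,4\,Q^{n_2}\,444\,31313 .
\end{gather*}
The word $Z$ has even length, $A_u$ is a palindrome of odd length, and $B$ is a palindrome of even length. For a large integer $h$, let
\[
w=4^*A_{3h}\,4\,B\,4\,A_{4h}\,4\,B\,4\,A_{5h}\,4\,B,\qquad\omega=\overline w,\qquad j_0=\lambda_0(\omega).
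\]
The length $N$ of $w$ is odd. We write $\sigma_k^\pm$ for the scales on the tracks $\omega^\pm$. Note that $\sigma_N^+=\sigma_N^-$.

We name three positions. The first two are the third letters of the first occurrence of $4444$ on each track: $s^+=6n_1+24$ on $\omega^+$ and $s^-=6n_2+8$ on $\omega^-$. Both are instances of (S). The third is $e=s^+-10$ on $\omega^+$, which is an instance of (E).

Each repetition of $P$ or $Q$ asymptotically divides the scale by
\[
\Lambda_P=(43+2\sqrt{462})^2\qquad\text{or}\qquad\Lambda=(987+2\sqrt{243542})^2,
\]
respectively. Hence $r:=\sigma^-_{s^-}/\sigma^+_{s^+}\sim c\,\Lambda_P^{n_1}\Lambda^{-n_2}$ for some $c>0$ as $n_1,n_2\to\infty$. All powers of $\Lambda_P$ and of $\Lambda$ are irrational and lie in different quadratic fields, so $\log\Lambda_P/\log\Lambda$ is irrational. We can therefore take $n_1,n_2$ arbitrarily large with
\begin{equation}\label{eq:r}
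2406<r<2410 .
\end{equation}

As $h\to\infty$, $j_0$ tends to $\nu^*=4+[0;Z\overline Q]+[0;B4Z\overline Q]$. These two tracks leave the tracks defining $\nu_F$ by negative branches, located at $e$ and at $s^-+1$. Thus $\nu^*<\nu_F$, and $\nu^*\to\nu_F$ as $n_1,n_2\to\infty$. We fix $n_1,n_2$ satisfying \eqref{eq:r} and
\begin{equation}\label{eq:choice}
\nu^*>\max\{t_0,\nu_F-\varepsilon\},\qquad q(Z)^2>2400\,r^2 .
\end{equation}
From now on $h$ is large. The constants implied by $O(\cdot)$ and $\asymp$ depend only on the choices made so far, and $o(1)$ refers to $h\to\infty$.

Let $\mu=(\alpha_1\cdots\alpha_N)^{-2}$, computed on $\omega^+$. Then $\sigma^\pm_{iN}\asymp\mu^i$ uniformly in $i$, and $\mu\asymp\Lambda^{-12h}$. We say that a scale or a size equal to $\Lambda^{-\tau h}$ has \emph{time} $\tau$. A bounded factor changes a time by $o(1)$.

The \emph{centers} of $\omega$ are the positions of the six displayed letters $4$ of $w$ and their translates by multiples of $N$. On the first period of each track, they are as follows, with times given up to $o(1)$ and $d_i=N-c_{6-i}$.
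\[
\begin{array}{l|cccccc}
\text{on }\omega^+ & c_1&c_2&c_3&c_4&c_5&N\\
\text{parity}&\text{even}&\text{odd}&\text{odd}&\text{even}&\text{even}&\text{odd}\\
\text{time}&3&3&7&7&12&12\\ \hline
\text{on }\omega^- & d_1&d_2&d_3&d_4&d_5&N\\
\text{parity}&\text{odd}&\text{odd}&\text{even}&\text{even}&\text{odd}&\text{odd}\\
\text{time}&0&5&5&9&9&12
\end{array}
\]

We call the subword $Q^u444$ of $A_u$ a \emph{long stretch}. Let $i$ be the last center before a long stretch on a track. Since $|Z|$ is even, the stretch has type $-(-1)^i$. By Lemma \ref{lem:stretch},
\begin{equation}\label{eq:long}
\text{every branch located in it after its second letter has sign }(-1)^i .
\end{equation}

\begin{lemma}\label{lem:values}
At every position that is not a center, $\lambda(\omega)<4.5278$. Moreover,
\[
j_0-\lambda_{c_1}(\omega)\asymp\Lambda^{-4h},\qquad j_0-\lambda_{c_i}(\omega)\asymp\Lambda^{-3h}\quad(2\le i\le5).
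\]
In particular, $m(\omega)=j_0$.
\end{lemma}

\begin{proof}
A $4$ that is not a center lies either between two $4$'s, or between $44$ and one of $31$, $323$ read outwards. Its value is at most $4+0.2363+0.2914$. The word $31313$ occurs only in $444\,31313\,43131$ and its transpose, where its middle letter has value at most $3+0.76394+0.76385$. All other positions are covered by \eqref{eq:three}.

Seen from any center, the two tracks begin with $A_u$ and $B4A_v$ for some $u\neq v$. The first leaves $Z\overline Q$ by a positive branch of size $\asymp\Lambda^{-u}$. The second leaves $B4Z\overline Q$ by a negative branch of size $\asymp\Lambda^{-v}$.

At $0$ and $c_1$ we have $u=3h$ and $v\ge4h$, so $\lambda-\nu^*$ is positive and $\asymp\Lambda^{-3h}$. At the other centers $u\ge4h$, so $-O(\Lambda^{-3h})\le\lambda-\nu^*\le O(\Lambda^{-4h})$. This proves the second estimate.

Finally, the first tracks at $0$ and at $c_1$ differ by $O(\Lambda^{-7h})$, while $v=5h$ at $0$ and $v=4h$ at $c_1$. This proves the first estimate.
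\end{proof}

\subsection{Local uniqueness}

Let $0<\delta\le\Lambda^{-20h}$, and let $\ub$ satisfy
\begin{equation}\label{eq:b}
\lambda_0(\ub)=m(\ub)\in[j_0-\delta,j_0+\delta].
\end{equation}
By \eqref{eq:choice} and Lemma \ref{lem:JMM}, we may transpose $\ub$ so that it agrees with $\omega$ on $[-7,9]$. We always do so, and we put
\[
\xi=[0;b^+]-[0;\omega^+],\qquad\eta=[0;b^-]-[0;\omega^-].
\]

\begin{proposition}[Local uniqueness]\label{prop:unique}
We have $|\xi|,|\eta|\le10^4\delta$.
\end{proposition}

\begin{proof}
Suppose not. Since $|\xi+\eta|\le\delta$, the numbers $\xi$ and $\eta$ have opposite signs, both exceed $\delta$ in modulus, and
\begin{equation}\label{eq:ratio}
\big||\xi/\eta|-1\big|<2\cdot10^{-4}.
\end{equation}
Let $k$ and $l$ be the locations of the branches $b^+$ and $b^-$, and let $\tau$ be the time of $|\xi|$. Both $\sigma_k^+$ and $\sigma_l^-$ have time $\tau+o(1)$.

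Suppose that one of the two branches is located in a long stretch following a center $i>0$, after its second letter. By \eqref{eq:long}, \eqref{eq:pin} and Lemma \ref{lem:values}, its size is $O(\sigma_i^\pm\Lambda^{-3h})$. Taking $i=d_1,c_2,d_3,c_4,d_5$ excludes, up to $o(1)$ at the endpoints, the times
\[
(0,3),\quad(3,6),\quad(5,8),\quad(7,10),\quad(9,12).
\]
Three cases remain.

\smallskip\noindent
\emph{Case 1: $\tau=o(1)$.} We first list the possible locations, using Lemma \ref{lem:stretch}.
\begin{itemize}
\item On $\omega^+$, a negative branch has $k\le s^+$. A positive branch has $k\in\{e,e+1\}$ or $k>s^+$.
\item On $\omega^-$, a positive branch has $l>s^-$. A negative branch has $l\le s^-$ or $d_1-4\le l<d_1$. Indeed, if $l>d_1$, then \eqref{eq:pin} gives $\tau\ge3-o(1)$.
\end{itemize}

Assume $\xi<0<\eta$. By (S) and \eqref{eq:r},
\begin{equation}\label{eq:switch}
\frac{|\xi|}{\sigma^+_{s^+}}\in[0.0245,0.0506]\cup[7.9,\infty),\qquad
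\frac{\eta}{\sigma^+_{s^+}}\in(0,0.0051]\cup[0.064,7.3].
\end{equation}
This contradicts \eqref{eq:ratio}.

Assume $\eta<0<\xi$ and $l\le s^-$. By (S), $|\eta|>58\,\sigma^+_{s^+}$, which rules out $k>s^+$. Thus $k\in\{e,e+1\}$, and (E) gives $\xi/\sigma^+_{e+4}\in[145,2631]$. The ratio $\sigma^-_{s^--6}/\sigma^+_{e+4}$ equals $r$ up to a relative error of $10^{-4}$. Hence (Q), applied to $\omega^-$ at $s^--6$, gives $|\eta|/\sigma^+_{e+4}\notin(130,19000)$. This contradicts \eqref{eq:ratio}.

Assume $\eta<0<\xi$ and $d_1-4\le l<d_1$. By (F),
\[
|\eta|/\sigma^-_{d_1}\in[0.44,1.135]\cup[1.99,2.215]\cup[2.337,141.5].
\]
Put $p=s^++1+6n_2$, and note that $d_1-6=s^-+1+6n_2$. The two tracks have the same letters from $s^+-8$ to $p$ and from $s^--8$ to $d_1-6$, respectively. Hence $\sigma^-_{d_1-6}/\sigma_p^+$ equals $r$ up to a relative error of $10^{-4}$. By (F) and \eqref{eq:r},
\[
43.55<\sigma_p^+/\sigma_{d_1}^-<43.65 .
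\]
Now (Q), applied to $\omega^+$ at the odd position $p$, gives
\[
\xi/\sigma^-_{d_1}\notin(0.14,1.19)\cup(1.87,2.221)\cup(2.332,340).
\]
This again contradicts \eqref{eq:ratio}.

\smallskip\noindent
\emph{Case 2: $\tau=3+o(1)$.} Here $l$ lies in the long stretch following $d_1$, so $\eta<0<\xi$ by \eqref{eq:long}. If $k>c_1$, then \eqref{eq:pin} at $c_1$ gives $\tau\ge7-o(1)$. Hence $k\le c_1$.

Let $s'=c_1-|Z|$ be the position at which $\omega^+$ leaves $Z\overline Q$. Then
\[
\xi\ge\sigma^+_{c_1}/100\ge\sigma^+_{s'}\,q(Z)^{-2}/400 .
\]
Seen from the center $-d_1$, the two tracks begin with $A_{5h}$ and $B4A_{3h}$. They agree with $\omega^+$ before $s'$ and with $\omega^-$ before $d_1+s'$, respectively. Therefore $j_0-\lambda_{-d_1}(\omega)\le2\sigma^+_{s'}$, and \eqref{eq:pin} gives $|\eta|\le3\sigma^-_{d_1}\sigma^+_{s'}$.

Since $B=UU^T$ with $U=31313Q^{n_2}44$, we also have
\[
\sigma^-_{d_1}\le(\sigma^-_{s^-})^2=(r\sigma^+_{s^+})^2\le r^2q(Z)^{-4}.
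\]
Thus $|\eta|/\xi\le1200\,r^2q(Z)^{-2}<1/2$ by \eqref{eq:choice}, a contradiction.

\smallskip\noindent
\emph{Case 3: $\tau\ge12-o(1)$.} Assume $\eta<0$. The center $-d_5=c_1-N$ has the same value as $c_1$, so \eqref{eq:pin} at $d_5$ gives $\tau\ge13-o(1)$. Hence $l>N$, and \eqref{eq:pin} at $N$ gives $|\eta|\le\delta$, a contradiction.

Thus $\xi<0<\eta$. The same use of \eqref{eq:pin} at $N$ shows that $k\le N$. Let $\bar s^+=N-s^-+1$ and $\bar s^-=N-s^++1$. These even positions are the third letters of the last occurrence of $4444$ before $N$ on $\omega^+$ and on $\omega^-$. Both are instances of (S). By Lemma \ref{lem:stretch}, we have $l>\bar s^-$, and either $k\le\bar s^+$ or $N-4\le k<N$.

Suppose $k\le\bar s^+$. For $0<j<N$, the standard identity for continuants gives
\[
\sigma_j^+\sigma^-_{N-j}=\sigma_N^+\,\big(\omega_j+\beta_j^++\beta^-_{N-j}\big)^2 .
\]
For $j=s^+-1$ and $j=\bar s^+$, the terms in parentheses agree to within $10^{-5}$. Up to relative errors of $10^{-4}$, we therefore have
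\[
\sigma^-_{\bar s^-}/\sigma^+_{\bar s^+}=\sigma^-_{s^--1}/\sigma^+_{s^+-1}=r .
\]
So \eqref{eq:switch} holds with $\bar s^+$ in place of $s^+$, which contradicts \eqref{eq:ratio}.

Suppose finally that $N-4\le k<N$. We apply (F) to $\omega^+$ and (R) to $\omega^-$, both at the odd position $N$, where the two scales coincide. We get
\[
|\xi|/\sigma_N^+\in[0.44,141.5],\qquad\eta/\sigma_N^+\notin(0.434,142),
\]
which contradicts \eqref{eq:ratio}.
\end{proof}

\subsection{Self-replication}

\begin{proposition}[Self-replication]\label{prop:replication}
There is $K\ge1$, independent of $h$, such that the following holds for every $\ub$ satisfying \eqref{eq:b}.
\begin{enumerate}
\item Either $\xi=0$, or $\xi=(-1)^i\theta\mu^i$ for some $i\ge2$ and $\theta\in[1/K,K]$.
\item If $\delta\le\Lambda^{-22h}$, then $b^-=\omega^-$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{prop:unique}, $\ub$ agrees with $\omega$ on $[-N,N]$. Suppose that one of its tracks branches at a position $k\in((i-1)N,iN]$, where $i\ge2$, with displacement $\zeta$. The displacement of the other track is $O(\delta)$.

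Apply \eqref{eq:effect} at the center $(i-1)N$ of the branching track. The main term has modulus at least a constant times $\mu$, which is much larger than $\delta$. Since $m(\ub)\le j_0+\delta$, this term is negative. Hence $\zeta$ has sign $(-1)^i$.

Next, \eqref{eq:effect} at the center $(i-2)N$ gives
\begin{equation}\label{eq:late}
|\zeta|=O(\delta\mu^{i-2}).
\end{equation}
For $i=2$, this bound is Proposition \ref{prop:unique}.

(1) On the right track, \eqref{eq:late} shows that $k$ lies at least $8-o(1)$ units of time after $(i-1)N$. It is therefore in or after the long stretch that follows $(i-1)N+c_4$. By \eqref{eq:long}, the branches in that stretch have sign $(-1)^{i-1}$. So $k$ comes after the stretch, and $iN-k=O(1)$. This proves (1).

(2) On the left track, with $\delta\le\Lambda^{-22h}$, \eqref{eq:late} shows that $k$ lies at least $10-o(1)$ units of time after $(i-1)N$. It therefore comes after the center $(i-1)N+d_5$, which has the parity of $i$. By \eqref{eq:effect}, the value at this center increases by at least a constant times $\Lambda^{-3h}$. In $\omega$ this value is $j_0-O(\Lambda^{-4h})$. Thus $m(\ub)>j_0+\delta$, a contradiction.
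\end{proof}

\subsection{Leaving the orbit}

A \emph{right cut of order $i\ge1$} replaces everything after position $2iN-4$ of $\omega^+$ by a safe tail. A \emph{left cut} does the same after position $N+d_5-4$ of $\omega^-$. Each cut turns the ending $44431313$ of a copy of $B$ into $444312\cdots$. It lowers a letter at an odd position, so its displacement is positive.

\begin{lemma}\label{lem:cut}
Let $\ua$ be obtained from $\omega$ by cuts.
\begin{enumerate}
\item After a right cut of order $1$ alone, $m(\ua)=\lambda_0(\ua)$ and $\lambda_0(\ua)-j_0\asymp\Lambda^{-24h}$.
\item After a left cut, with or without a right cut, $m(\ua)=\lambda_0(\ua)$ and $\lambda_0(\ua)-j_0\asymp\Lambda^{-21h}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bounds in the proof of Lemma \ref{lem:values} still hold at the retained positions that are not centers, and $\lambda\le t_0$ on the tails. So only the retained centers matter.

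By \eqref{eq:effect}, a cut decreases the values at odd centers. It increases the value at an even center by $\asymp\Lambda^{-\tau h}$, where $\tau$ is the time separating that center from the cut. The effects of two cuts add.

For a right cut, $\tau\ge24$ at even multiples of $N$, and $\tau\ge5$ at all other even centers. For the left cut, $\tau=21$ at $0$ and $\tau\ge45$ at the other even multiples of $N$. Also, for the left cut, $\tau\ge21$ at the even centers congruent to $c_1$ modulo $N$, and $\tau\ge4$ at the remaining even centers. All these times are up to $o(1)$.

By Lemma \ref{lem:values}, the centers that are not multiples of $N$ stay below $j_0$. Among the multiples of $N$, the center $0$ receives the largest increase in both (1) and (2).
\end{proof}

\section{Large boundary at $\nu_F$}\label{sec:boundary}

We now prove Theorem \ref{thm:boundary}. We keep the right track $\omega^+$, and make a left cut with a safe tail $v_2v_3\cdots$ of the form
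\[
v_i=g_-\gamma_ig_+\,2^{\epsilon_i}\,2P^R2,\qquad\gamma_i\in\cB^*,\quad\epsilon_i\in\{0,1\}.
\]

The words are chosen recursively, using constants $K'$ and $R$ fixed below. Let $u$ be the part of the left track before $v_i$. We allow any $\gamma_i\in\cB^*$ such that
\[
q(ug_-\gamma_i)^{-2}\le K'\mu^i
\]
and no shorter initial concatenation of $\gamma_i$ satisfies this inequality. We then choose $\epsilon_i$ so that the stretch $P^R$ in $v_i$ has type $-(-1)^i$.

Take $K'$ large enough that the scale at the first letter of this stretch exceeds $200K\mu^i$. Then take $R$ large enough that the scale at its last letter is below $\mu^i/(2K)$. Neither constant depends on $h$ or $i$. The recursion can start, because the cut has scale $\asymp\Lambda^{-21h}$, which is much larger than $\mu^2$. The scale at the end of $v_i$ is $\asymp\mu^i$.

Let $y$ be any left track obtained in this way. A branch of $y$ with size in $[\mu^i/(2K),2K\mu^i]$ is located in the stretch $P^R$ of $v_i$. By Lemma \ref{lem:stretch}, for every $i\ge2$,
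\begin{equation}\label{eq:avoid}
\text{no branch of $y$ has displacement }-(-1)^i\theta\mu^i\text{ with }\theta\in[1/(2K),2K].
\end{equation}
Let $T$ be the set of the numbers $t=4+[0;\omega^+]+[0;y]$. By Lemma \ref{lem:cut} and \eqref{eq:choice}, we have $t-j_0\asymp\Lambda^{-21h}$ and $T\subset(\nu_F-\varepsilon,\nu_F)$.

\begin{lemma}
$T\subset L$.
\end{lemma}

\begin{proof}
Replace $v_iv_{i+1}\cdots$ by $\overline2$, and make a right cut of order $i$ with tail $\overline2$. We obtain a sequence $\overline2\,W_i\,\overline2$. By Lemma \ref{lem:cut}, its Markov value is attained at $0$, so it tends to $t$ as $i\to\infty$. This value is the limit of the Markov values of the periodic sequences $\overline{W_i2^n}$ as $n\to\infty$. Hence it lies in the closed set $L$, and so does $t$.
\end{proof}

\begin{lemma}
For $t\in T$ and $i\ge2$, the number $t_i=t-(-1)^i\mu^i$ is not in $M$.
\end{lemma}

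\begin{proof}
Suppose $t_i=\lambda_0(\ub)=m(\ub)$. Then \eqref{eq:b} holds with $\delta=\Lambda^{-20h}$. By Proposition \ref{prop:replication}(1), either $\xi=0$ or $\xi=(-1)^j\theta\mu^j$ with $j\ge2$ and $\theta\in[1/K,K]$. Put $n=i$ in the first case and $n=\min\{i,j\}$ in the second. Since $\mu$ is small,
\[
[0;b^-]-[0;y]=-(-1)^i\mu^i-\xi=-(-1)^n\theta'\mu^n
\]
with $\theta'\in[1/(2K),2K]$. This contradicts \eqref{eq:avoid}.
\end{proof}

The numbers $t_i$ converge to $t$ from alternate sides. Thus gaps of $M$ accumulate at every $t\in T$ from both sides, and $T\subset\partial L\cap\partial M$.

It remains to estimate $\dim_HT$. For $i\ge3$, the intervals $I(\gamma_i)$ given by the allowed choices have disjoint interiors and lengths $\asymp\mu$, and they cover $K(\cB)$. Since $\dim_HK(\cB)>s$, there are at least $c\mu^{-s}$ of them, where $c>0$ does not depend on $h$ or $i$.

Distribute mass equally among the choices at each step. The intervals determined by $v_2,\dots,v_i$ have disjoint interiors, lengths $\asymp\mu^i$, and masses at most $(c\mu^{-s})^{2-i}$. An interval of length between $\mu^{i+1}$ and $\mu^i$ meets $O(1)$ of them. The mass distribution principle gives
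\[
\dim_HT\ge\frac{\log(c\mu^{-s})}{\log(1/\mu)}=s-o(1).
\]
Let $h\to\infty$, and then $s\to D(\nu_F)$. Together with Lemma \ref{lem:D}, this proves Theorem \ref{thm:boundary}.\qed

\section{New portions of $M\setminus L$ near $\nu_F$}\label{sec:difference}

We now prove Theorem \ref{thm:difference}. Let $J=(j_0,j_0+\Lambda^{-22h})$. For large $h$, this interval lies in $(\nu_F-\varepsilon,\nu_F)$.

Suppose that a periodic sequence $\ub$ has $m(\ub)\in J$. After a shift and possibly a transposition, Proposition \ref{prop:replication}(2) gives $b^-=\omega^-$. By periodicity $\ub=\omega$, whose Markov value $j_0$ is not in $J$. Since $J$ is open, it follows that $L\cap J=\varnothing$.

Now make a right cut of order $1$ with tail $g_-\gamma_1\gamma_2\cdots$, where $\gamma_i\in\cB$. By Lemma \ref{lem:cut}(1), the Markov value of the resulting sequence is attained at $0$ and lies in $J$. These values form the image of $K(\cB)$ under a M\"obius map. Hence $\dim_H((M\setminus L)\cap J)>s$. Since $s<D(\nu_F)$ was arbitrary,
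\[
\dim_H\big((M\setminus L)\cap[\nu_F-\varepsilon,\nu_F]\big)\ge D(\nu_F)\qquad\text{for every }\varepsilon>0 .
\]

For the reverse inequality we use \cite[Theorems 1.1 and 1.2]{EJM}. The interval $[4.5251,4.5279)$ is one of the good intervals of that paper. Consequently, if a maximal gap $(\ell_1,\ell_2)$ of $L$ lies in this interval and contains an accumulation point of $M$, then $\dim_H(M\cap(\ell_1,\ell_2))=D(\ell_1)$. A gap containing no accumulation point of $M$ meets $M$ in a countable set.

By Theorem \ref{thm:boundary}, there is a point $t\in L\cap(4.5251,\nu_F)$. The set $(M\setminus L)\cap[t,\nu_F]$ is covered by countably many maximal gaps of $L$ contained in $[t,\nu_F]$, and $D$ is non-decreasing. So this set has dimension at most $D(\nu_F)$, which gives the equality for $\varepsilon\le\nu_F-t$.

Finally, $M\setminus L\subset(-\infty,\nu_F)$ by Freiman's theorem, so $\sup(M\setminus L)=\nu_F$. The numerical bounds follow from Lemma \ref{lem:D} and \cite{MMPV}.\qed

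\end{document}
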